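\documentclass{amsart}

\usepackage{amssymb,amsthm,amsmath,times}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\midp}{\mathrm{mid}}
\newcommand{\fin}{\nolinebreak\hspace{\stretch{1}}$\lhd$}

\begin{document}

\title[Logarithmic compression into CAT($0$)-spaces]{A solvable group with logarithmic compression into every CAT($0$)-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We use barycentric averaging to show that an explicit four-generator solvable group $G$ has no Lipschitz map into any CAT($0$)-space with better than logarithmic compression. No assumption is made on the dimension, local compactness or smoothness of the target. More precisely, $G$ contains an element $a$ such that $a^m$ has word length $m$, but every $1$-Lipschitz map $f$ from $G$ to a CAT($0$)-space $(X,d)$ satisfies
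\[\inf_{g\in G}d\big(f(g),f(ga^m)\big)\leq C\log m\qquad\hbox{for all }m\geq 2,\]
where $C$ is an absolute constant. The logarithm is sharp for this group. It follows that there are graphs of bounded degree, and even finitely presented groups, whose compression exponent is zero in every CAT($0$)-space.
\end{abstract}

\parskip 7pt

\section{Introduction}

Let $(X,d)$ be a CAT($0$)-space; our reference for these is Bridson and Haefliger~\cite{BriHae99}. Austin~\cite{Aus11a} proved a pointwise ergodic theorem for actions of amenable groups and functions taking values in $X$, with barycentres in place of averages, and Navas~\cite{Nav13} extended it to integrable functions. The geometric input to both proofs is that taking barycentres does not increase distances. Austin asked whether his theorem has applications to group actions on CAT($0$)-spaces. In this note we apply the same kind of averaging to a basic problem in that subject: how much of the geometry of an arbitrary finitely generated group can be seen in a space of nonpositive curvature?

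Suppose that $\Gamma$ is a finitely generated group with word length $|\cdot|$ and left-invariant word metric $|g^{-1}h|$. The \textbf{compression} of a Lipschitz map $f:\Gamma\to X$ is the function
\[\rho_f(s):=\inf\{d(f(g),f(h)):\ |g^{-1}h|\geq s\},\]
and $f$ is a \textbf{coarse embedding} if $\rho_f(s)\to\infty$. Following Guentner and Kaminker~\cite{GueKam04}, the \textbf{compression exponent} of $\Gamma$ in $X$ is the supremum of those $\alpha>0$ for which some Lipschitz $f$ has $\liminf_{s\to\infty}s^{-\alpha}\rho_f(s)>0$, and is zero if there are none.

For linear targets, groups with poor compression are well understood. Arzhantseva, Dru\c tu and Sapir~\cite{ArzDruSap09} constructed groups with exponent zero in all uniformly convex Banach spaces. Austin~\cite{Aus11b} constructed a solvable group with at most logarithmic compression into the Lebesgue spaces, and Olshanskii and Osin~\cite{OlsOsi13} found amenable groups with arbitrarily poor compression into uniformly convex Banach spaces.

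These constructions start from expanders or from related families of finite metric spaces. However, Gromov~\cite{Gro03} and Kondo~\cite{Kon12} showed that some expanders embed into CAT($0$)-spaces with bounded distortion, and no graphs of bounded degree are known to be expanders for all CAT($0$)-targets (see Mendel and Naor~\cite{MenNao15}). Gromov's question~\cite{Gro93} whether every metric space embeds coarsely into a CAT($0$)-space was answered only in 2019, when Eskenazis, Mendel and Naor~\cite{EskMenNao19} proved that $\ell_p$ does not for $p>2$. Their obstruction lives on grids of unbounded dimension, which do not have bounded geometry. For groups, Pauls~\cite{Pau01} ruled out quasi-isometric embeddings of nonabelian nilpotent Lie groups and their lattices. The cube inequality used for wreath products by Arzhantseva, Guba and Sapir~\cite{ArzGubSap06} also holds in CAT($0$)-spaces, and gives upper bounds on the exponent as low as $1/2$. We know of no earlier example below that value.

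We will show that the exponent can vanish for all CAT($0$)-targets at once, and will determine the best possible compression of our example.

Let $\bbQ_2$ denote the $2$-adic numbers and $\bbZ_2$ the $2$-adic integers. Let $G$ be the group generated by the following four permutations of $\bbQ_2\times\bbZ$:
\begin{align*}
u(x,y)&=(x+1,y), & a(x,y)&=\big(x,\ y+1_{\bbZ_2}(x)\big),\\
t(x,y)&=(2x,y), & r(x,y)&=\big(x,\ (-1)^{1_{\bbZ_2}(x)}y\big).
\end{align*}
It is solvable of derived length at most four, as we will see in Section~\ref{sec:main}, and so it is amenable. Each generator changes $|y|$ by at most $1$, and $a^m(0,0)=(0,m)$. Therefore
\[|a^m|=m\qquad\hbox{for all }m\geq 0.\]

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $(X,d)$ be any CAT($0$)-space, $f:G\to X$ any $1$-Lipschitz map and $(F_n)_{n\geq 1}$ any right F\o lner sequence in $G$. Then for every $m\geq 2$ we have
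\[\limsup_{n\to\infty}\frac{1}{|F_n|}\sum_{g\in F_n}d\big(f(g),f(ga^m)\big)^2\leq (C\log m)^2.\]
In particular $\rho_f(m)\leq C\log m$, and the compression exponent of $G$ in $X$ is zero.
\end{thm}

We will deduce this from the corresponding fact about actions: although $\langle a\rangle$ is undistorted in $G$, it is at least exponentially distorted in every action of $G$ on a CAT($0$)-space.

\begin{thm}\label{thm:action}
Suppose that $G$ acts by isometries on a CAT($0$)-space $(X,d)$, and that each of $a,r,t,u$ moves the point $o\in X$ by at most $1$. Then
\[d(o,a^mo)\leq C\log m\qquad\hbox{for all }m\geq 2,\]
where $C$ is an absolute constant.
\end{thm}

The logarithm cannot be improved in either theorem.

\begin{prop}\label{prop:sharp}
There are an isometric action of $G$ on a complete separable CAT($0$)-space $X$, a point $o\in X$ and constants $c,c'>0$ such that
\[d(o,go)\geq c\log|g|-c'\qquad\hbox{for all }g\neq 1.\]
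\end{prop}

The word problem in $G$ is solvable, so $G$ is recursively presented. Olshanskii~\cite{Ols97} proved that every finitely generated, recursively presented group is an undistorted subgroup of a finitely presented group. Restricting maps to that subgroup gives the following.

\begin{cor}
There is a finitely presented infinite group such that every Lipschitz map $f$ from it to any CAT($0$)-space has $\rho_f(s)=O(\log s)$. \qed
\end{cor}

\textbf{Remark}\quad We do not decide whether some finitely generated group has no coarse embedding at all into a CAT($0$)-space. Such a group could not be amenable, since amenable groups embed coarsely into Hilbert space. Theorem~\ref{thm:main} shows that a general embedding theorem, if there is one, can guarantee at most logarithmic compression. \fin

The closest precedent for our argument is~\cite{EskMenNao19}, which also smooths a map by iterated midpoints and then applies the martingale inequality of Mendel and Naor~\cite{MenNao13}, a nonlinear form of Pisier's. Its conclusion is roughly as follows. If all products of subsets of $n$ commuting isometries have bounded displacement, then one of those isometries can be raised to a power of order $\sqrt{n}$ while its displacement grows only by a constant factor. In a finitely generated group $n$ must stay bounded, so the estimate has to be iterated, and the constant factors then accumulate to a power of $m$.

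We avoid this loss in two ways. First, we remain at the averaged point from one step to the next, where the displacement has actually decreased. Secondly, we stop averaging just before we reach the isometry that is selected. All averages taken so far then commute with the whole subgroup needed in later steps, so they cannot increase its displacements. As a result, each doubling of $m$ costs only an additive constant.

Section~\ref{sec:average} contains the facts about averaging that we need. Theorems~\ref{thm:main} and~\ref{thm:action} are proved in Section~\ref{sec:main}, and Proposition~\ref{prop:sharp} in Section~\ref{sec:sharp}.

\section{Averaging over commuting isometries}\label{sec:average}

We write $\midp(x,y)$ for the midpoint of $x$ and $y$, which is the barycentre of $\frac12(\delta_x+\delta_y)$. No other barycentres will be needed, so $X$ does not have to be complete. We use two standard inequalities (see Chapters II.1 and II.2 of~\cite{BriHae99}). The first is the two-point case of the contraction property behind~\cite{Aus11a}:
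\begin{equation}\label{eq:contract}
d\big(\midp(x,y),\midp(x',y')\big)\leq \tfrac12 d(x,x')+\tfrac12 d(y,y').
\end{equation}
The second is the Bruhat--Tits inequality, which characterizes CAT($0$)-spaces among geodesic spaces:
\begin{equation}\label{eq:BT}
d\big(z,\midp(x,y)\big)^2\leq \tfrac12 d(z,x)^2+\tfrac12 d(z,y)^2-\tfrac14 d(x,y)^2.
\end{equation}
We will also use without comment that, for isometries $g$ and $h$,
\[d(x,ghx)\leq d(x,gx)+d(x,hx)\quad\hbox{and}\quad d(x,gx)\leq d(x',gx')+2d(x,x').\]

Given an isometry $e$ of $X$, define its \textbf{averaging map} $P_e:X\to X$ by
\[P_e(x):=\midp(x,ex).\]

\begin{lem}\label{lem:commute}
The map $P_e$ is $1$-Lipschitz, and it commutes with every isometry that commutes with $e$.
\end{lem}

\textbf{Proof}\quad The first assertion follows from~(\ref{eq:contract}). If $g$ commutes with $e$, then uniqueness of midpoints gives $gP_e(x)=\midp(gx,egx)=P_e(gx)$. \qed

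The next lemma is a special case of the martingale inequality of~\cite{MenNao13}. We include the short proof.

\begin{lem}\label{lem:cube}
Let $e_1,\ldots,e_n$ be commuting isometries of $X$, and write $e_S:=\prod_{j\in S}e_j$. Suppose that $z\in X$ satisfies $d(z,e_Sz)\leq R$ for every $S\subseteq\{1,\ldots,n\}$. Then there is some $j$ for which the point
\[z':=P_{e_{j-1}}\circ\cdots\circ P_{e_1}(z)\]
(interpreted as $z$ if $j=1$) satisfies
\[d(z,z')\leq R\qquad\hbox{and}\qquad d(z',e_jz')\leq \frac{2R}{\sqrt n}.\]
\end{lem}

\textbf{Proof}\quad Put $z_0:=z$ and $z_j:=P_{e_j}(z_{j-1})$. For $S\subseteq\{j+1,\ldots,n\}$ we have
\begin{equation}\label{eq:mart}
e_Sz_j=\midp\big(e_Sz_{j-1},\ e_{S\cup\{j\}}z_{j-1}\big),
\end{equation}
and the two points on the right are at distance $d(z_{j-1},e_jz_{j-1})$ from each other. Balls are convex, so induction on $j$ shows that all the points~(\ref{eq:mart}) lie within distance $R$ of $z$. In particular $d(z,z_j)\leq R$ for every $j$.

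Now let
\[V_j:=\frac{1}{2^{n-j}}\sum_{S\subseteq\{j+1,\ldots,n\}}d(z,e_Sz_j)^2.\]
Applying~(\ref{eq:BT}) to each of the midpoints~(\ref{eq:mart}) and averaging over $S$ gives
\[V_j\leq V_{j-1}-\tfrac14 d(z_{j-1},e_jz_{j-1})^2.\]
Since $V_0\leq R^2$ and $V_n\geq 0$, it follows that
\[\sum_{j=1}^n d(z_{j-1},e_jz_{j-1})^2\leq 4R^2.\]
Choose $j$ to make the summand smallest, so that $z'=z_{j-1}$. \qed

\textbf{Remark}\quad It is essential below that $e_j$ itself does not appear in the formula for $z'$. \fin

\section{Proof of the main theorems}\label{sec:main}

We first describe the structure of $G$. Let $D$ be the infinite dihedral group of maps $y\mapsto\pm y+m$ with $m\in\bbZ$. Let $L$ be the group of locally constant functions $\phi:\bbQ_2\to D$ that equal the identity outside a compact set. It acts on $\bbQ_2\times\bbZ$ by $(x,y)\mapsto(x,\phi(x)y)$. Let $B:=\langle t,u\rangle$, which is the group of maps $x\mapsto 2^kx+q$ with $k\in\bbZ$ and $q\in\bbZ[1/2]$, acting on the first coordinate.

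For a compact open set $I\subseteq\bbQ_2$, let $L(I)$ consist of those $\phi\in L$ that are trivial outside $I$. Let $a_I$ and $r_I$ be the members of $L(I)$ whose values on $I$ are $y\mapsto y+1$ and $y\mapsto -y$ respectively. Thus $a=a_{\bbZ_2}$ and $r=r_{\bbZ_2}$. The groups $L(I)$ and $L(J)$ commute when $I\cap J=\emptyset$, and
\[\beta a_I\beta^{-1}=a_{\beta I},\qquad \beta r_I\beta^{-1}=r_{\beta I}\qquad\hbox{for }\beta\in B.\]
Since $B$ acts transitively on the balls of $\bbQ_2$, the $B$-conjugates of $a$ and $r$ generate $L$. Hence
\[G=L\rtimes B,\]
and both factors are metabelian. We will need one further identity:
\begin{equation}\label{eq:comm}
a_J^{2m}=a_I^m\,r_J\,a_I^{-m}\,r_J\qquad\hbox{whenever }J\subseteq I\hbox{ and }m\in\bbZ.
\end{equation}
Indeed, the reflections reverse the sign of the second translation over $J$, while the two translations cancel over $I\setminus J$.

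\textbf{Proof of Theorem~\ref{thm:action}}\quad The hypothesis implies that $d(go,ho)\leq|g^{-1}h|$ for all $g,h\in G$.

For $1\leq j\leq 64$ let $w_j:=u^{j-1}t^6$. The balls $w_j\bbZ_2=j-1+64\bbZ_2$ form a partition of $\bbZ_2$. Let $\ell$ be the largest word length among the elements $w_j$ and the finitely many elements $r_J$ for which $J$ is a union of some of these balls. This is an absolute constant. Put
\[K:=5\ell+2\qquad\hbox{and}\qquad R:=2K+2\ell=12\ell+4.\]

Fix $m\geq 2$. Let $N:=\lfloor\log_2m\rfloor$ and $m_k:=\lfloor m/2^{N-k}\rfloor$ for $0\leq k\leq N$. Then
\[m_0=1,\qquad m_N=m\qquad\hbox{and}\qquad m_{k+1}\in\{2m_k,2m_k+1\}.\]
We will construct elements $\beta_k\in B$ and $1$-Lipschitz maps $A_k:X\to X$ for $0\leq k\leq N$. Writing
\[I_k:=\beta_k\bbZ_2\qquad\hbox{and}\qquad x_k:=A_k(\beta_ko),\]
they will have the following properties:
\begin{itemize}
\item[(i)] $A_k$ commutes with every element of $L(I_k)$;
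\item[(ii)] $d\big(x_k,a_{I_k}^{m_k}x_k\big)\leq K$;
\item[(iii)] $d(x_k,\beta_ko)\leq k(R+2\ell)$.
\end{itemize}
Observe that property (i) implies
\begin{equation}\label{eq:inherit}
d(x_k,\phi x_k)=d\big(A_k(\beta_ko),A_k(\phi\beta_ko)\big)\leq|\beta_k^{-1}\phi\beta_k|\qquad\hbox{for all }\phi\in L(I_k).
\end{equation}

For $k=0$ we take $\beta_0$ and $A_0$ to be the identity. Now suppose that $\beta_k$ and $A_k$ have been constructed for some $k<N$. Partition $I_k$ into the balls $J_j:=\beta_kw_j\bbZ_2$, and consider the commuting elements
\[e_j:=a_{J_j}^{2m_k},\qquad 1\leq j\leq 64.\]
Given $S\subseteq\{1,\ldots,64\}$, put $J:=\bigcup_{j\in S}J_j$. By~(\ref{eq:comm}),
\[e_S=a_{I_k}^{m_k}\,r_J\,a_{I_k}^{-m_k}\,r_J.\]
The first and third factors each move $x_k$ by at most $K$, by (ii). The second and fourth each move it by at most $|\beta_k^{-1}r_J\beta_k|\leq\ell$, by~(\ref{eq:inherit}). Therefore
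\[d(x_k,e_Sx_k)\leq R\qquad\hbox{for every }S.\]

Lemma~\ref{lem:cube} now supplies an index $j$ such that the map $P:=P_{e_{j-1}}\circ\cdots\circ P_{e_1}$ and the point $z':=P(x_k)$ satisfy
\begin{equation}\label{eq:gain}
d(x_k,z')\leq R\qquad\hbox{and}\qquad d(z',e_jz')\leq R/4=3\ell+1.
\end{equation}
Define
\[\beta_{k+1}:=\beta_kw_j\qquad\hbox{and}\qquad A_{k+1}:=P\circ A_k,\]
so that $I_{k+1}=J_j$.

The elements $e_1,\ldots,e_{j-1}$ are supported on balls disjoint from $J_j$. By Lemma~\ref{lem:commute}, $P$ is therefore $1$-Lipschitz and commutes with $L(J_j)$. The same holds for $A_k$, because $J_j\subseteq I_k$. This proves (i) at stage $k+1$.

Next, $z'=A_{k+1}(\beta_ko)$ and $x_{k+1}=A_{k+1}(\beta_kw_jo)$, so
\begin{equation}\label{eq:move}
d(x_{k+1},z')\leq|w_j|\leq\ell.
\end{equation}
Together with~(\ref{eq:gain}), this gives $d(x_{k+1},e_jx_{k+1})\leq 5\ell+1$. The element $a_{I_{k+1}}^{m_{k+1}}$ equals either $e_j$ or $e_ja_{I_{k+1}}$. By~(\ref{eq:inherit}) at stage $k+1$, the element $a_{I_{k+1}}$ moves $x_{k+1}$ by at most $|a|=1$. In either case
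\[d\big(x_{k+1},a_{I_{k+1}}^{m_{k+1}}x_{k+1}\big)\leq 5\ell+2=K,\]
which is (ii). Finally, (\ref{eq:gain}) and~(\ref{eq:move}) give
\begin{align*}
d(x_{k+1},\beta_{k+1}o)&\leq d(x_{k+1},z')+d(z',x_k)+d(x_k,\beta_ko)+d(\beta_ko,\beta_{k+1}o)\\
&\leq \ell+R+k(R+2\ell)+\ell,
\end{align*}
which is (iii). This completes the construction.

Since $a_{I_N}^m=\beta_Na^m\beta_N^{-1}$, properties (ii) and (iii) at stage $N$ yield
\[d(o,a^mo)=d\big(\beta_No,a_{I_N}^m\beta_No\big)\leq K+2N(R+2\ell).\]
As $1\leq N\leq\log_2m$, this is the required bound. \qed

To pass from actions to arbitrary maps we let $G$ act on an $L^2$-space of $X$-valued functions. For Hilbert targets this device is due to Gromov (see de Cornulier, Tessera and Valette~\cite{CorTesVal07}), and Naor and Peres~\cite{NaoPer11} developed it for Banach spaces.

\textbf{Proof of Theorem~\ref{thm:main}}\quad Fix $m\geq 2$. After passing to a subsequence of $(F_n)_{n\geq 1}$, we may assume that the limit superior in the statement is a limit. Choose a non-principal ultrafilter $\omega$, and for bounded $\psi:G\to\bbR$ put
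\[M(\psi):=\lim_{n\to\omega}\frac{1}{|F_n|}\sum_{g\in F_n}\psi(g).\]
This is a mean on $G$, and it is invariant under right translations.

Let $Y$ be the set of maps $h:G\to X$ with $\sup_g d(h(g),f(g))<\infty$. Give it the pseudometric
\[d_2(h,h'):=\sqrt{M\big(d(h(\cdot),h'(\cdot))^2\big)},\]
and identify maps at distance zero. Interpolating pointwise along the geodesics of $X$ gives geodesics in $Y$. Applying $M$ to~(\ref{eq:BT}) shows that their midpoints satisfy the Bruhat--Tits inequality for $d_2$. Hence $Y$ is a CAT($0$)-space.

For $\gamma\in G$ define $(\gamma h)(g):=h(g\gamma)$. This lies in $Y$ whenever $h$ does, because $d(f(g\gamma),f(g))\leq|\gamma|$. It defines a left action of $G$ on $Y$, which is isometric by the invariance of $M$. Each generator moves the point $f\in Y$ by at most $1$. Theorem~\ref{thm:action} therefore gives
\[d_2(f,a^mf)\leq C\log m,\]
which is the first assertion. The second follows because $g$ and $ga^m$ are at distance $m$ for every $g$. \qed

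\textbf{Remark}\quad The only properties of midpoints that we have used are equivariance, (\ref{eq:contract}) and~(\ref{eq:BT}). Suppose that~(\ref{eq:BT}) is weakened to
\[d\big(z,\midp(x,y)\big)^p\leq \tfrac12 d(z,x)^p+\tfrac12 d(z,y)^p-\kappa\,d(x,y)^p\]
for some $p\geq 2$ and $\kappa>0$. Then Lemma~\ref{lem:cube} holds with $(\kappa n)^{-1/p}R$ in place of $2R/\sqrt n$. We may replace $64$ by any power of two that is at least $4^p/\kappa$, and $d_2$ by its $L^p$ analog. So both theorems hold, for the same group $G$, in all $p$-uniformly convex Busemann spaces, with $C$ depending only on $p$ and $\kappa$. \fin

\section{Sharpness of the logarithm}\label{sec:sharp}

\textbf{Proof of Proposition~\ref{prop:sharp}}\quad Write each $g\in G$ as $\phi\beta$, where $\phi\in L$ and $\beta(x)=2^kx+q$. For an integer $N\geq 1$, say that $g$ has \textbf{size at most $N$} if
\begin{itemize}
\item[(a)] $|k|\leq N$, and $\phi$ is constant on the cosets of $2^N\bbZ_2$;
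\item[(b)] $q\in 2^{-N}\bbZ$, and $\phi$ is trivial outside $2^{-N}\bbZ_2$;
\item[(c)] $|q|\leq 2^N$, and $|\phi(x)(0)|\leq 2^N$ for all $x$.
\end{itemize}
All absolute values here are the real ones. If these conditions hold, then $\beta=t^{-N}u^{2^Nq}t^{N+k}$. Moreover $\phi$ is a product of $4^N$ factors, indexed by $0\leq i<4^N$, of which the $i^{\mathrm{th}}$ is the conjugate by $t^{-N}u^it^{2N}$ of some $a^m$ or $a^mr$ with $|m|\leq 2^N$. Hence
\begin{equation}\label{eq:size}
|g|\leq C_016^N
\end{equation}
for an absolute constant $C_0$. We will bound the size of $g$ using two trees and two hyperbolic spaces.

Let $G_0$ be the kernel of the homomorphism $g\mapsto k$. Suppose that $s\in\{t,t^{-1}\}$, and that $H\leq G_0$ is such that the subgroups $s^iHs^{-i}$ increase with $i$ and exhaust $G_0$. Then $G$ is an ascending HNN extension of $H$. Its Bass--Serre tree has vertex set $G/H$, and each vertex $gH$ has a single outgoing edge, which leads to $gsH$. If $H$ and $gH$ are at distance at most $N$ in this tree, then $s^iH=gs^jH$ for some $i,j\geq 0$ with $i+j\leq N$. Consequently
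\[|k|\leq N\qquad\hbox{and}\qquad gt^{-k}\in s^NHs^{-N}.\]

We use this twice. First take $s=t$, and let $H$ consist of the elements of $G_0$ for which $\phi$ is constant on the cosets of $\bbZ_2$. This gives a tree $T_1$ such that (a) holds whenever $g$ moves its base vertex by at most $N$. Secondly take $s=t^{-1}$, and let $H$ consist of the elements of $G_0$ with $q\in\bbZ$ and $\phi\in L(\bbZ_2)$. This gives a tree $T_2$ with the same property for (b).

Next, for a real Hilbert space $E$ let $\bbH(E):=E\times(0,\infty)$ be the upper half-space with its hyperbolic metric and base point $(0,1)$. It is complete and CAT($0$), and any action on $E$ by similarities extends to an isometric action on $\bbH(E)$. A point $(\xi,h)$ within distance $N$ of the base point has $\|\xi\|\leq\sinh N\leq e^N$.

The group $G$ acts by similarities on $\bbR$ through its quotient $B$, and there $g$ sends $0$ to $q$. It also acts by similarities on $L^2(\bbQ_2)$ by the formula
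\[(g\xi)(x):=\phi(x)\big(\xi(\beta^{-1}x)\big),\]
where Haar measure is normalized to give $\bbZ_2$ mass $1$. There $g$ sends $0$ to the function $x\mapsto\phi(x)(0)$.

Now let
\[X:=T_1\times T_2\times\bbH(\bbR)\times\bbH\big(L^2(\bbQ_2)\big)\]
with the $\ell_2$-product metric and the diagonal action, and let $o$ be the tuple of base points. Suppose that $d(o,go)\leq N$. Then (a) and (b) hold, and $|q|\leq e^N$. The function $x\mapsto\phi(x)(0)$ has $L^2$-norm at most $e^N$ and is constant on balls of measure $2^{-N}$, so it is bounded by $2^{N/2}e^N\leq 4^N$. Thus $g$ has size at most $2N$, and~(\ref{eq:size}) gives $|g|\leq C_0256^N$. Taking $N=\lfloor d(o,go)\rfloor+1$ and then taking logarithms proves the proposition. \qed

\parskip 0pt

\end{document}
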